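\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lm}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\kk}{\Bbbk}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\act}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\osc}{osc}
\newcommand{\tHam}{\widetilde{\Ham}}

\title[$p$-adic boundary characters]{$p$-adic boundary characters and non-displaceable tori in projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

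\begin{document}

\begin{abstract}
For every $n\ge2$, we construct a continuum of linearly independent Calabi quasimorphisms on the Hamiltonian diffeomorphism group of $\CP^n$, and an infinite-dimensional flat for Hofer's metric. We also determine exactly which Chekanov-type tori in $\CP^n$ are displaceable. For $n=2$, this proves a conjecture of Tonkonog and Vianna.

The proofs evaluate the boundary character of a Lagrangian at a critical point defined over a $p$-adic field, and include the valuation in the action filtration. The valuation of the critical point then appears as the flux of a Lagrangian isotopy. The method applies to every monotone torus whose disk potential has an algebraic critical point with a non-unit coordinate. In particular, it applies to all complex quadrics of dimension at least two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

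Entov and Polterovich~\cite{EP03} showed that a field factor in the quantum homology of a closed monotone symplectic manifold $X$ gives a Calabi quasimorphism on the universal cover of $\Ham(X)$. Their basic example was $\CP^n$. A Lagrangian whose Floer homology is supported on the factor is superheavy~\cite{EP09}, and disjoint superheavy Lagrangians distinguish quasimorphisms. Using bulk deformations, Fukaya--Oh--Ohta--Ono~\cite{FOOO12,FOOO19} found a continuum of disjoint non-displaceable tori in $S^2\times S^2$, and with it a continuum of quasimorphisms. On $S^2$, Lagrangian links give infinitely many quasimorphisms and infinite-dimensional flats for Hofer's metric~\cite{CGHMSS,PS23}.

In $\CP^2$, there is a natural candidate for such a continuum. It is the family of Chekanov-type tori $T_a$, $0<a<1$, which is monotone at $a=1/3$ and collapses onto $\R P^2$ as $a\to0$. Tonkonog and Vianna~\cite{TV18} proved that $T_a$ cannot be displaced from the Clifford torus for $a\le1/9$. They conjectured that $T_a$ is non-displaceable for every $a<1/3$, although its bulk-deformed Floer cohomology vanishes.

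The difficulty can be read off from the disk potential. With $A=(1-a)/2$, it is
\[
 T^{A}u+T^{1-2A}u^{-2}(w+2+w^{-1}).
\]
Its critical points satisfy $w=1$ and $u^3=8T^{1-3A}$. The holonomy $u$ must have valuation zero. In the usual Novikov field every nonzero integer has valuation zero, and this forces $A=1/3$.

Our approach has a parallel in the work of Kosloff~\cite{Kos26}. He obtains a character of quantum cohomology by evaluating one-point disk counts at a critical point in a family of deformations of a Lagrangian. When the customary coefficient ring erases the counts he needs, he replaces the ring: graded commutativity kills the counts with several boundary points, so he gives it up. He also proposes that the divisibility of a disk count by a prime should govern Floer cohomology modulo that prime.

In this paper, we take up this arithmetic theme and address a different loss of information. The usual Novikov field forgets the divisibility of disk counts, so we replace it by a field in which a prime has positive valuation. That valuation is a free real parameter. If we give $2$ the valuation $A-1/3$, the equation above has a solution for every $A\ge1/3$. We prove that the resulting boundary character respects the action filtration, provided the filtration includes the valuation. Each value of the parameter then gives its own quasimorphism. Our critical points are local systems, so the proofs need neither the open WDVV equations of~\cite{Kos26} nor virtual techniques.

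The role of coefficients has several precedents. Tonkonog and Vianna work over $\Z/8$, and Evans and Lekili~\cite{EL15} found Floer cohomology for the Chiang Lagrangian in characteristic five. Kawamoto and Shelukhin~\cite{KS24} showed that the quasimorphism of $\CP^n$ depends on the characteristic of the ground field. Varying the characteristic gives at most countably many quasimorphisms, and we know of no earlier continuum on $\CP^n$ for $n\ge2$. For quadrics, Kawamoto~\cite{Kaw22} distinguished two. Torsion over integral Novikov rings is classical in Morse--Novikov theory~\cite{Far04}, and Lagrangian Floer theory over the integers is developed in~\cite{FOOO13}. We also use Fukaya's device of taming one almost complex structure by two symplectic forms~\cite{Fuk10}.

Section~\ref{sec:structure} lists the properties of integral Floer theory that we use. Section~\ref{sec:valued} constructs spectral invariants over valued fields, and Section~\ref{sec:character} proves the estimate for the boundary character. Section~\ref{sec:projective} treats projective space. Section~\ref{sec:quadric} treats general monotone tori and quadrics.

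\subsection{Geometric setting and notation}

\subsubsection{Hamiltonians}
Let $(X,\omega)$ be a closed connected symplectic manifold of dimension $2n$. We assume $[\omega]=\lambda c_1$ on $\pi_2(X)$ with $\lambda>0$, and that the minimal Chern number $N$ is finite. A Hamiltonian $H$ is \emph{normalized} if each $H_t$ has mean zero. It generates an element $\tilde\phi_H$ of the universal cover $\tHam(X)$, with endpoint $\phi_H$. Put $\bar H_t=-H_{1-t}$ and $\osc F=\max F-\min F$. The Hofer norm of $\phi$ is the infimum of $\int_0^1\osc H_t\,dt$ over all $H$ with $\phi_H=\phi$.

A \emph{Calabi quasimorphism} is a homogeneous quasimorphism $\nu$ such that $\nu(\tilde\phi_H)=\int_0^1\int_XH_t\,\omega^n\,dt$ whenever $H$ is supported in a displaceable open set. An \emph{infinite-dimensional flat} is an isometric group embedding
\[
 \bigl(C_c^\infty(0,1),\osc\bigr)\longrightarrow\Ham(X).
\]

\subsubsection{Disk potentials}
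For a Lagrangian $L$, write $\mu_L$ for the Maslov index. Tori carry the translation-invariant spin structure. The disk potential of a monotone torus is
\[
 W(\rho)=\sum_{\mu_L(B)=2}n_B\,\rho(\partial B),\qquad \rho\in\operatorname{Hom}(H_1(L;\Z),\kk^\times),
\]
where $\kk$ is a field and $n_B\in\Z$ counts holomorphic disks of class $B$ through a point of $L$.

\subsubsection{Chekanov-type tori}\label{sss:chekanov}
Give $\CP^n$ the Fubini--Study form with lines of area one, so $\lambda=1/(n+1)$. In the chart $z_0=1$, put
\[
 Z=\{|z_1|=\dots=|z_n|\ne0\},\qquad \varpi(z)=z_1\cdots z_n.
\]
The group $G$ of diagonal matrices in $SU(n)$ acts freely on $Z$, and $\varpi\colon Z\to\C^\times$ is the symplectic reduction. The diagonal line covers the reduced space $n$ times. So the reduced area of $\C^\times$ is $1/n$, and that of $\{0<|\varpi|<1\}$ is $1/(n+1)$.

For a smoothly embedded closed disk $\Delta\subset\C^\times$, set
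\[
 T_\Delta=Z\cap\varpi^{-1}(\partial\Delta).
\]
This is a Lagrangian torus. Compactly supported Hamiltonian isotopies of $\C^\times$ lift, so its Hamiltonian isotopy class depends only on the reduced area $A\in(0,1/n)$ of $\Delta$. We denote it by $T(A)$. For $n=2$, it is the torus $T_a$ of~\cite{TV18} with $a=1-2A$.

\subsection{Results}

\subsubsection{Projective space}

\begin{thm}[Displaceability of Chekanov-type tori]\label{thm:tori}
Let $n\ge2$. The torus $T(A)\subset\CP^n$ is Hamiltonian displaceable if and only if $A<1/(n+1)$. For $A\ge1/(n+1)$, it also cannot be displaced from the Clifford torus.
\end{thm}

For $n=2$, this is the conjecture of Tonkonog and Vianna, together with the extension of their theorem from $a\le1/9$ to $a\le1/3$.

\begin{thm}[A continuum of quasimorphisms]\label{thm:qm}
Let $n\ge2$. For each $A\in[\frac1{n+1},\frac1n)$, there is a Hofer-Lipschitz Calabi quasimorphism $\nu_A\colon\Ham(\CP^n)\to\R$ such that
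\[
 \nu_A(\phi_F)=-F|_{T(A)}
\]
for every normalized autonomous $F$ that is constant on $T(A)$. The $\nu_A$ are linearly independent and have uniformly bounded defects. Moreover, $\Ham(\CP^n)$ contains an infinite-dimensional flat.
\end{thm}

Both theorems are proved in Section~\ref{ss:proofs}.

\subsubsection{Monotone tori and quadrics}

\begin{thm}[Non-unit critical points]\label{thm:general}
Let $L\subset X$ be a monotone Lagrangian torus. Suppose its potential has a critical point $\rho\colon H_1(L;\Z)\to\overline\Q{}^\times$ that takes a value which is not an algebraic unit. Then $L$ lies in a smooth family $L_r$, $0\le r<\epsilon$, of pairwise disjoint non-displaceable Lagrangian tori, and $\Ham(X)$ contains an infinite-dimensional flat.
\end{thm}

No semisimplicity of quantum homology is assumed.

\begin{cor}[Quadrics]\label{cor:quadric}
The conclusions of Theorem~\ref{thm:general} hold for the monotone quadric $Q^n\subset\CP^{n+1}$, $n\ge2$. Moreover, $\Ham(Q^n)$ carries a continuum of linearly independent Hofer-Lipschitz homogeneous quasimorphisms.
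\end{cor}

The proofs are in Section~\ref{sec:quadric}. For $n=2$, a continuum of tori and of quasimorphisms was obtained in~\cite{FOOO12,FOOO19}.

\subsection{Directions for future research}

\subsubsection{Lagrangian spheres}
Theorem~\ref{thm:general} requires a monotone torus. Suppose instead that $X$ contains an even-dimensional Lagrangian sphere whose three-point discriminant, in the sense of~\cite{Kos26}, is divisible by $p$. Do the $p$-adic critical points of its non-commutative family give a continuum of heavy sets near the sphere? We do not prove this.

\subsubsection{Continuity}
Differences of spectral quasimorphisms over a fixed field can be $C^0$-continuous~\cite{Kaw22}. We do not know whether this holds for $\nu_A-\nu_{A'}$.

\section{Structure maps}\label{sec:structure}

\subsection{Hamiltonian Floer theory over the integers}

Write $QH_*(X)=H_*(X)[q^{\pm1}]$ for quantum homology. Here $|q|=2N$, and the unit $1=[X]$ has degree $2n$. For nondegenerate $H$, the Floer complex $C_*(H)$ is the free abelian group on capped contractible one-periodic orbits $\bar x$. Two cappings are identified if they differ by a sphere of Chern number zero. The complex has finite rank in each degree. The action is
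\[
 \act_H(\bar x)=\int_0^1H_t(x(t))\,dt-\int_{\bar x}\omega,
\]
and multiplication by $q$ raises it by $\lambda N$.

We use the following standard facts. All the maps are defined over $\Z$. See \cite[Chapter~12]{MS12} and~\cite{EP03}, and~\cite{Zap15,KS24} for integer coefficients.

\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} The differential does not increase action. The PSS map identifies the homology with $QH_*(X)$, with any coefficients.
\item\label{H2} Continuation maps $C(H)\to C(K)$ commute with PSS on homology and increase action by at most $\int_0^1\max(K_t-H_t)\,dt$.
\item\label{H3} For every $\delta>0$, after small perturbations of the Hamiltonians, the pair-of-pants product $C(H)\otimes C(K)\to C(H\#K)$ increases action by at most $\delta$. It induces the quantum product $\star$.
\item\label{H4} The complex $C_*(\bar H)$ is dual to $C_{2n-*}(H)$, and dual generators have opposite actions. The induced pairing $\langle\,,\rangle$ satisfies $\langle a\star b,c\rangle=\langle a,b\star c\rangle$.
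\item\label{H5} Let $\gamma$ be a loop generated by a normalized Hamiltonian $K$. There are $d\in\Z$ and $\mathfrak a\in\R$, and for every $H$ an isomorphism $C_*(H)\to C_{*+2d}(K\#H)$ that maps generators to generators, up to sign, and raises action by $\mathfrak a$. It induces multiplication by an invertible class $S\in QH_{2n+2d}(X;\Z)$. For a contractible loop, one can take $d=\mathfrak a=0$ and $S=1$.
\item\label{H6} For each displaceable open set $U$, there is a constant $C_U$ with the following property. For every $H$ supported in $U$, the spectral invariant of $1$, computed with integral cycles, is at most $C_U$. This is the energy--capacity inequality; see also~\cite{Ush10}.
\end{enumerate}

\subsection{Monotone models and pearl complexes}

Let $L\subset(X,\omega)$ be a closed connected oriented spin Lagrangian, not necessarily monotone.

\begin{dfn}[Monotone model]
A \emph{monotone model} for $L$ is a symplectic form $\omega_0$, cohomologous to $\omega$, such that:
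\begin{enumerate}[label=(\roman*)]
\item $L$ is Lagrangian for $\omega_0$, and $\omega_0(B)=\frac\lambda2\mu_L(B)$ for all $B\in\pi_2(X,L)$;
\item some $\omega_0$-compatible almost complex structure is tamed by $\omega$.
\end{enumerate}
\end{dfn}

By (ii), the two forms define the same Maslov index and the same quantum product. Tameness is an open condition, so we may fix a generic $J$ as in (ii). Every nonconstant $J$-holomorphic disk on $L$ has Maslov index at least two.

Fix a Morse--Smale pair on $L$ and a homomorphism $\rho\colon H_1(L;\Z)\to\kk^\times$. Let $\mathcal P$ be the pearl complex of the monotone Lagrangian $L\subset(X,\omega_0)$. It is the finite-dimensional $\kk$-vector space spanned by the critical points $y$. Its differential counts rigid chains of gradient segments and $J$-holomorphic disks, and a chain of total class $B$ has weight $\rho(\partial B)$. Denote its homology by $HF(L,\rho)$. We use two facts from~\cite{BC07,BC12}; see also~\cite{CO06,Zap15}.

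\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} $HF(L,\rho)$ is a unital algebra. Counting disks with an interior constraint gives a unital homomorphism
\[
 \cL\colon QH_*(X;\kk)\longrightarrow HF(L,\rho),\qquad \cL(q)=1.
\]
\item\label{L2} If $L$ is a torus, $\rho$ takes algebraic values, and $\rho$ is a critical point of $W$, then $HF(L,\rho)\ne0$.
\end{enumerate}

On a divisor class, $\cL$ is the corresponding derivative of the one-point disk count, evaluated at $\rho$. Following~\cite{Kos26}, we call $\cL$ the \emph{boundary character}. We do not need its values to be scalars.

\section{Valued coefficients and spectral invariants}\label{sec:valued}

\subsection{The level of a chain}

Let $\kk$ be a field with a non-archimedean valuation $v\colon\kk\to\R\cup\{\infty\}$. The trivial valuation is allowed. Every integer has nonnegative valuation. For a chain $\xi=\sum\xi_{\bar x}\bar x\in C_d(H)\otimes\kk$, define
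\[
 \ell_v(\xi)=\max_{\bar x}\bigl(\act_H(\bar x)-v(\xi_{\bar x})\bigr).
\]
The ultrametric inequality gives the following principle.
\begin{equation}\label{eq:principle}
\parbox{0.85\textwidth}{\emph{A map defined over $\Z$ that increases action by at most $E$ increases $\ell_v$ by at most $E$.}}
\end{equation}
The same holds for bilinear maps. For a nonzero homogeneous class $a\in QH_*(X;\kk)$, let $c_v(a,H)$ be the infimum of $\ell_v$ over cycles representing $a$.

\begin{lm}\label{lm:duality}
Let $H$ be nondegenerate. Then $c_v(a,H)$ is finite, and there is a homogeneous class $b$ with
\[
 \langle a,b\rangle=1,\qquad c_v(b,\bar H)\le-c_v(a,H).
\]
\end{lm}

\begin{proof}
This is non-archimedean Gaussian elimination; compare~\cite{UZ16}. Work in the degree of $a$. We claim that every subspace $V$ is the kernel of a projection $\pi$, onto the span of a subset of the generators, that does not increase $\ell_v$.

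If $V\ne0$, choose $0\ne\beta\in V$ and a generator $\bar x$ attaining $\ell_v(\beta)$. The map $\xi\mapsto\xi-(\xi_{\bar x}/\beta_{\bar x})\beta$ projects onto the span of the other generators. It does not increase $\ell_v$, because the subtracted term has level $\act_H(\bar x)-v(\xi_{\bar x})$. The claim follows by induction on $\dim V$.

Let $V$ be the space of boundaries and let $\xi$ represent $a$. Then $c_v(a,H)=\ell_v(\pi\xi)$, which is finite. Choose a generator $\bar y$ attaining $\ell_v(\pi\xi)$, and put
\[
 \eta(\cdot)=(\pi\,\cdot)_{\bar y}\big/(\pi\xi)_{\bar y}.
\]
This functional kills boundaries and satisfies $\eta(\xi)=1$. By~\ref{H4}, it is a cycle for $\bar H$. For each generator $\bar x$, we have $\act_H(\bar y)-v((\pi\bar x)_{\bar y})\le\act_H(\bar x)$. Hence
\[
 -\act_H(\bar x)-v(\eta(\bar x))\le-\act_H(\bar y)+v((\pi\xi)_{\bar y})=-c_v(a,H).
\]
Take $b=[\eta]$.
\end{proof}

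By~\eqref{eq:principle} and~\ref{H2},
\begin{equation}\label{eq:lipschitz}
 c_v(a,K)-c_v(a,H)\le\int_0^1\max(K_t-H_t)\,dt.
\end{equation}
So $c_v$ is independent of auxiliary data and extends continuously to all Hamiltonians. By~\ref{H3}, whenever $a\star b\ne0$,
\begin{equation}\label{eq:triangle}
 c_v(a\star b,H\#K)\le c_v(a,H)+c_v(b,K).
\end{equation}
By~\ref{H5}, the value at a normalized $H$ depends only on $\tilde\phi_H$. We denote it by $c_v(a,\tilde\phi_H)$.

For a small Morse function, a generator of degree $d$ is a critical point times $q^j$ with $2Nj\le d$. Consequently,
\begin{equation}\label{eq:integral}
 c_v(a,0)\le\lambda d/2\qquad\text{if $a$ is the image of a class in }QH_d(X;\Z).
\end{equation}

\subsection{Homogenization}

Let $e\in QH_{2n}(X;\kk)$ be a nonzero idempotent. By \eqref{eq:lipschitz} and~\eqref{eq:triangle}, the limit
\[
 \zeta_{e,v}(H)=\lim_{m\to\infty}\frac{c_v(e,H^{\#m})}{m}
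\]
exists and is finite. We write $\zeta_{e,v}(\tilde\phi)$ for its value on a normalized Hamiltonian generating $\tilde\phi$. This function is Lipschitz for Hofer's metric, by~\eqref{eq:lipschitz}.

\begin{dfn}[Simple idempotents]
The idempotent $e$ is \emph{simple} if $e\star QH_0(X;\kk)$ is one-dimensional and its generator is invertible in the algebra $e\star QH_*(X;\kk)$.
\end{dfn}

In that case, normalize the generator $\Theta$ by $\langle e,\Theta\rangle=1$. Denote its inverse by $\Theta'$, which has degree $4n$. The next proposition follows the arguments of~\cite{EP03}.

\begin{prop}\label{prop:zeta}
The function $\zeta=\zeta_{e,v}$ has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\zeta(H)\le\int_0^1\max H_t\,dt$ and $\zeta(H)+\zeta(\bar H)\ge0$. Adding a function of time to $H$ adds its integral to $\zeta(H)$.
\item For each $\gamma\in\pi_1\Ham(X)$, there is a number $I(\gamma)$, independent of $\kk$, $v$ and $e$, such that $\zeta(\gamma\tilde\phi)=\zeta(\tilde\phi)+I(\gamma)$ for all $\tilde\phi$.
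\item If $H$ is supported in a displaceable open set, then $\zeta(H)=0$.
\item If $e$ is simple, then $\zeta$ is a homogeneous quasimorphism on $\tHam(X)$ with defect at most $2c_v(\Theta',0)$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (a) follows from \eqref{eq:lipschitz} and~\eqref{eq:triangle}.

For (b), recall that $\gamma$ is central. By~\ref{H5},
\[
 c_v(e,\gamma^m\tilde\phi^m)=c_v(S^{-m}\star e,\tilde\phi^m)+m\mathfrak a.
\]
The classes $S^{\pm m}$ are integral, of degree $2n\pm2dm$. Applying \eqref{eq:triangle} and~\eqref{eq:integral} to both gives
\[
 \bigl|c_v(S^{-m}\star e,\tilde\phi^m)-c_v(e,\tilde\phi^m)+\lambda dm\bigr|\le\lambda n.
\]
Thus (b) holds with $I(\gamma)=\mathfrak a-\lambda d$.

For (c), the level of an integral cycle is at most its action. So \ref{H6} and~\eqref{eq:triangle} give $c_v(e,H^{\#m})\le C_U+c_v(e,0)$. Hence $\zeta(H)\le0$. The same holds for $\bar H$, and (a) gives equality.

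For (d), take $a=e$ in Lemma~\ref{lm:duality}. Since $\langle e,e\star b\rangle=1$, we have $e\star b=\Theta$, and hence $\Theta'\star b=e$. Write $c=c_v(e,\cdot)$ and $D=c_v(\Theta',0)$. By \eqref{eq:triangle} and continuity,
\[
 c(\tilde\phi)+c(\tilde\phi^{-1})\le D\qquad\text{for all }\tilde\phi.
\]
Therefore
\[
 c(\tilde\phi\tilde\psi)\le c(\tilde\phi)+c(\tilde\psi)\le c(\tilde\phi\tilde\psi)+D.
\]
It follows that $\zeta\le c\le\zeta+D$, which proves (d).
\end{proof}

By (a), (c) and (d), a simple idempotent gives the Calabi quasimorphism $-\bigl(\int_X\omega^n\bigr)\zeta_{e,v}$ on $\tHam(X)$.

\subsection{Heavy sets and flats}

As in~\cite{EP09}, a compact set $L$ is \emph{heavy} for $\zeta$ if $\zeta(F)\ge\min_LF$ for every autonomous $F$. By Proposition~\ref{prop:zeta}(c), a heavy set is non-displaceable. If $e$ is simple, then $\zeta(-F)=-\zeta(F)$, so a heavy set satisfies
\begin{equation}\label{eq:superheavy}
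 \min_LF\le\zeta(F)\le\max_LF.
\end{equation}

\begin{lm}\label{lm:flats}
Let $f\colon X\to\R$ be smooth. Suppose that for each $r\in(0,1)$ the level $f^{-1}(r)$ contains a set that is heavy for some $\zeta_r=\zeta_{e_r,v_r}$. Then $g\mapsto\phi_{g\circ f}$ is an infinite-dimensional flat.
\end{lm}

\begin{proof}
The functions $g\circ f$ Poisson commute, so the map is a homomorphism. The Hofer norm of $\phi_{g\circ f}$ is at most $\osc g$.

For $r,r'\in(0,1)$, consider $\zeta_r(\tilde\phi)+\zeta_{r'}(\tilde\phi^{-1})$. By Proposition~\ref{prop:zeta}(b), it depends only on the endpoint $\phi$. By Proposition~\ref{prop:zeta}(a), it is at most the Hofer norm of $\phi$. For $\phi=\phi_{g\circ f}$, heaviness gives
\[
 \zeta_r(g\circ f)+\zeta_{r'}(-g\circ f)\ge g(r)-g(r').
\]
Choose $r$ and $r'$ at which $g$ attains its maximum and minimum.
\end{proof}

\section{The boundary character and the action filtration}\label{sec:character}

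Fix $L$, a monotone model $\omega_0$, and the data $J$ and $\mathcal P$ of Section~\ref{sec:structure}. Hamiltonian vector fields and actions always refer to $\omega$. Relative classes $B$ are taken modulo spheres of Chern number zero.

\subsection{Integral counts}

Let $H$ be nondegenerate, with no one-periodic orbit contained in $L$. Consider solutions $\sigma\colon(-\infty,0]\times S^1\to X$ of
\[
 \partial_s\sigma+J_{s,t}(\partial_t\sigma-X_{H_t})=0,\qquad
 \sigma(-\infty,\cdot)=x,\qquad\sigma(0,\cdot)\subset L.
\]
Here $J_{s,t}$ is tamed by $\omega$. It equals $J$ near $s=0$ and agrees with the Floer data near $-\infty$.

At $\sigma(0,0)$, attach a pearl trajectory ending at a critical point $y$ of Morse index $|y|$. Let $B$ be the sum of $[\bar x\#\sigma]$ and the classes of the disks in the trajectory. The space of these configurations has expected dimension
\[
 |\bar x|-n-|y|+\mu_L(B).
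\]
Let $m_B(\bar x,y)\in\Z$ be the signed count when this dimension is zero, and set $m_B(\bar x,y)=0$ otherwise.

Gluing the PSS domain to the half-cylinder, and then turning off the Hamiltonian term, gives a one-parameter family of equations on the disk. The family ends at the equation that defines $\cL$. Let $k_B(z,y)\in\Z$ count its rigid solutions, with pearl trajectories attached in the same way. Here $z$ is a generator of the Morse complex computing $QH_*(X)$.

\begin{prop}\label{prop:counts}
For generic data, these counts are well defined and have the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $m_B(\bar x,y)\ne0$, then
\[
 \omega(B)\ge\int_0^1\min_LH_t\,dt-\act_H(\bar x).
\]
\item Fix the two generators and $E\in\R$. Then only finitely many $B$ with $\omega(B)\le E$ have $m_B\ne0$ or $k_B\ne0$. For each type of count, the generators determine $\mu_L(B)$.
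\item The identities saying that $m$ is a chain map, and that $k$ is a homotopy from $m\circ\mathrm{PSS}$ to the chain map defining $\cL$, hold separately in each class $B$.
\end{enumerate}
\end{prop}

\begin{proof}
For $\omega=\omega_0$, this is the closed--open map of Albers~\cite{Alb05}, in the pearl model of~\cite{BC07} and with the orientations of~\cite{Zap15}. That construction uses monotonicity to bound energy and to bound the indices of bubbles and of non-simple disks. We check each point.

\emph{Energy.} The energy of $\sigma$ is
\[
 \act_H(\bar x)-\int_0^1H_t(\sigma(0,t))\,dt+\omega(\bar x\#\sigma).
\]
It is nonnegative. Each attached disk has positive $\omega$-area, since $\omega$ tames $J$. This proves (a). It also bounds the total energy in terms of $\omega(B)$. In the one-parameter family, the bound changes by a constant depending only on $H$. Gromov--Floer compactness for $\omega$ therefore applies in each class and gives the finiteness in (b). The last assertion of (b) follows from the dimension formula.

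\emph{Transversality.} The component carrying the Hamiltonian term is made regular, with transverse evaluation maps, by a domain-dependent perturbation. The attached disks are $J$-holomorphic, so their moduli spaces are exactly those of the monotone Lagrangian $L\subset(X,\omega_0)$. In~\cite{BC07}, a chain of disks that are not simple or not absolutely distinct is replaced by a reduced chain of smaller Maslov index. The index drops by at least two, because every nonconstant $J$-holomorphic disk has Maslov index at least two. As there, such chains do not occur in expected dimension at most one.

\emph{Bubbling.} A sphere bubble is holomorphic for an $\omega$-tame structure, so it has positive Chern number. A disk bubble forms at the boundary, where the almost complex structure is $J$, so it has Maslov index at least two. Discarding a sphere bubble, or a disk bubble attached away from the marked points, lowers the expected dimension by at least two. Such bubbles therefore do not occur in dimension at most one.

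The remaining ends of the one-dimensional spaces are the usual ones. A gradient segment shrinking to a point cancels against a disk splitting off at a marked point. Morse breaking, Floer breaking, and the two ends of the family give the terms of the required identities. The total class is constant along each component of a moduli space, which proves (c).
\end{proof}

\subsection{The estimate}

\begin{thm}[Boundary character estimate]\label{thm:estimate}
Let $(\kk,v)$ be complete, and suppose that
\begin{equation}\label{eq:flux}
 v\bigl(\rho(\partial B)\bigr)=\omega(B)-\omega_0(B)\qquad\text{for all }B\in\pi_2(X,L).
\end{equation}
Let $a\in QH_{2n}(X;\kk)$ satisfy $\cL(a)\ne0$. Then there is a constant $C$ such that, for all $H$,
\[
 c_v(a,H)\ge\int_0^1\min_LH_t\,dt-C.
\]
In particular, $L$ is heavy for $\zeta_{e,v}$ whenever $\cL(e)\ne0$.
\end{thm}

\begin{proof}
By~\eqref{eq:lipschitz}, we may assume that $H$ is as in Proposition~\ref{prop:counts}. Put $M=\int_0^1\min_LH_t\,dt$, and define
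\[
 \Phi(\bar x)=\sum_{y,B}m_B(\bar x,y)\,\rho(\partial B)\,y\in\mathcal P.
\]
For fixed $\bar x$ and $y$, the number $\omega_0(B)=\frac\lambda2\mu_L(B)$ is the same in all nonzero terms. By \eqref{eq:flux} and Proposition~\ref{prop:counts}(b), only finitely many terms have valuation below any given bound. So the series converges in $\kk$. The same applies to the series formed from $k_B$.

The two differentials and the PSS map are given by finite sums. Hence Proposition~\ref{prop:counts}(c) shows that $\Phi$ is a chain map, and that $[\Phi(\xi)]=\cL(a)$ for every cycle $\xi$ representing $a$.

Suppose $|\bar x|=2n$ and $m_B(\bar x,y)\ne0$. Then $\mu_L(B)=|y|-n\le0$, so $\omega_0(B)\le0$. Since $m_B(\bar x,y)$ is an integer, Proposition~\ref{prop:counts}(a) gives
\[
 v\bigl(m_B(\bar x,y)\rho(\partial B)\bigr)\ge\omega(B)-\omega_0(B)\ge M-\act_H(\bar x).
\]
Thus every coefficient of $\Phi(\xi)$ has valuation at least $M-\ell_v(\xi)$.

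Since $\cL(a)\ne0$, there is a linear functional $\theta$ on $\mathcal P$ that kills boundaries and takes the value $1$ on $\cL(a)$. Put $C=-\min_yv(\theta(y))$. This constant does not depend on $H$. Then
\[
 0=v\bigl(\theta(\Phi(\xi))\bigr)\ge-C+M-\ell_v(\xi).
\]
Taking the infimum over $\xi$ proves the estimate. For the last assertion, apply it to $a=e$ and $H=mF$, divide by $m$, and let $m\to\infty$.
\end{proof}

\section{Chekanov-type tori in projective space}\label{sec:projective}

We use the notation of Section~\ref{sss:chekanov}, with $n\ge2$ and $T=T_\Delta$.

\subsection{Relative classes}

Let $\Gamma$ be the class of a line. Let $\beta$ be the class of a lift of $\Delta$ to the diagonal line. For $m\in\Z^n$ with $\sum m_i=0$, let $\alpha_m$ be the class of a disk in $\C^n$ bounded by an orbit of the circle in $G$ with weights $m$. These classes generate $H_2(\CP^n,T)$.

Choose a point $c$ in the interior of $\Delta$, and put
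\[
 D_0=\{z_0=0\},\qquad D_c=\{z_1\cdots z_n=cz_0^n\}.
\]
Both divisors are disjoint from $T$. The areas, Maslov indices, and intersection numbers are
\begin{equation}\label{eq:table}
\begin{array}{c|cccc}
 &\omega&\mu_T&\cdot D_0&\cdot D_c\\ \hline
 \Gamma&1&2n+2&1&n\\
 \beta&A&2&0&1\\
 \alpha_m&0&0&0&0
\end{array}
\end{equation}
Indeed, over $\Delta$ the map $\varpi$ is a trivial $(\C^\times)^{n-1}$-bundle, which gives the second row. For the third row, the moment map of $G$ vanishes on $T$, and $G$ lies in $SU(n)$ and preserves $\varpi$. Hence
\begin{equation}\label{eq:maslov}
 \mu_T(B)=2B\cdot(D_0+D_c),
\end{equation}
and $T$ is monotone exactly when $A=1/(n+1)$.

\subsection{The potential}

Write $u=\rho(\partial\beta)$ and $\rho(\partial\alpha_m)=w_1^{m_1}\cdots w_n^{m_n}$, where $w$ is defined up to scaling. The following formula is due to Auroux~\cite{Aur07} for $n=2$ and to Pascaleff and Tonkonog~\cite{PT20} in general. We include a proof because we need it in this basis.

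\begin{lm}\label{lm:potential}
For the standard complex structure, the disks of Maslov index two on $T$ are regular, and
\[
 W=u+\frac{(w_1+\dots+w_n)^n}{u^n\,w_1\cdots w_n}.
\]
In particular, $u=n$, $w=(1,\dots,1)$ is a critical point.
\end{lm}

\begin{proof}
Fix $P\in T$, and let $\sigma\colon\D\to\CP^n$ be a disk of Maslov index two through $P$. By~\eqref{eq:maslov}, it meets $D_0\cup D_c$ exactly once. Parametrize it so that this happens at $0$ and $\sigma(1)=P$.

Suppose $\sigma$ meets $D_c$. Then $\varpi\circ\sigma$ is a biholomorphism onto $\Delta$, determined by its values at $0$ and $1$. The ratios $z_i/z_j$ have no zeros or poles and have modulus one on the boundary. So they are constant. There is exactly one such disk, and its class is $\beta$.

Suppose $\sigma$ meets $D_0$. Since it misses $D_c$, each affine coordinate $z_i$ has a simple pole at $0$. The map $\varpi\circ\sigma$ omits $c$, so it has degree $n$ onto the exterior of $\Delta$. Therefore
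\[
 \varpi(\sigma(t))=\varphi(t^n),
\]
where $\varphi$ is the Riemann map onto that exterior with $\varphi(0)=\infty$ and $\varphi(1)=\varpi(P)$. This function has $n$ simple zeros, and each is a zero of exactly one $z_i$.

Given an assignment of these zeros to the coordinates, let $B_i$ be the Blaschke product with the zeros assigned to $z_i$, normalized by $B_i(1)=1$. The boundary condition forces $z_i=P_iB_ig$ for a single function $g$, with
\[
 g^n=\frac{\varphi(t^n)}{\varpi(P)\,B_1\cdots B_n},\qquad g(1)=1.
\]
The right side has no zeros, and its only pole has order $n$. So $g$ exists and is unique. Thus every assignment gives exactly one disk. If $z_i$ has $m_i+1$ zeros, the class of the disk is $\Gamma-n\beta+\alpha_m$.

It remains to check regularity and signs. The infinitesimal action of $G$ and the derivative of $\sigma$ define a holomorphic map of bundle pairs
\[
 (\C^{n-1}\oplus T\D,\ \R^{n-1}\oplus TS^1)\longrightarrow(\sigma^*T\CP^n,\ \sigma^*TT).
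\]
It is an isomorphism along the boundary, where $\varpi\circ\sigma$ is an immersion. Both pairs have Maslov index two, so its determinant has no zeros. Hence it is an isomorphism everywhere. It also respects the invariant framings, up to homotopy and a possible reversal of the orientation of $T$, which does not affect the count. So $\sigma$ is regular and has the same sign as the standard disk in $(\C^\times)^{n-1}\times\C$. This sign is $+1$ by~\cite{CO06}.

Summing over the assignments gives the formula. At $w=(1,\dots,1)$, the derivatives in $w$ vanish, and $\partial_uW=1-n^{n+1}u^{-n-1}$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:tori} and~\ref{thm:qm}}\label{ss:proofs}

Fix a prime $p$ dividing $n$. For $A\ge1/(n+1)$, let $v_A$ be the nonnegative multiple of the $p$-adic valuation on $\Q_p$ with
\[
 v_A(n)=A-\frac1{n+1}.
\]
The group $QH_0(\CP^n;\Z)$ is generated by $[\pt]$, which is invertible over $\Z$. So the idempotent $1$ is simple over every field. Put $\zeta_A=\zeta_{1,v_A}$.

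\begin{prop}\label{prop:heavy}
If $\Delta$ has area $A\ge1/(n+1)$, then $T_\Delta$ is heavy for $\zeta_A$. So is the Clifford torus.
\end{prop}

\begin{proof}
For $0<\epsilon\le1$, let $g_\epsilon$ be the projective transformation that multiplies $z_1,\dots,z_n$ by $\epsilon$. It maps $T_\Delta$ to $T_{\epsilon^n\Delta}$. The area of $\epsilon^n\Delta$ is continuous in $\epsilon$ and tends to zero with $\epsilon$. Choose $\epsilon$ so that this area is $1/(n+1)$.

Then $\omega_0=g_\epsilon^*\omega$ is a monotone model for $T_\Delta$, since both forms are K\"ahler for the standard complex structure. By~\eqref{eq:table}, the difference $\omega-\omega_0$ vanishes on $\Gamma$ and on every $\alpha_m$. It takes the value $A-1/(n+1)$ on $\beta$.

Let $\rho$ be the critical point of Lemma~\ref{lm:potential}. Then $\rho(\partial\beta)=n$ and $\rho(\partial\alpha_m)=1$, so \eqref{eq:flux} holds for $v_A$. By \ref{L1} and~\ref{L2}, we have $\cL(1)\ne0$. Theorem~\ref{thm:estimate} proves the first assertion.

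The Clifford torus is monotone, and $\rho=1$ is a critical point of its potential $x_1+\dots+x_n+(x_1\cdots x_n)^{-1}$; see~\cite{CO06}. Apply Theorem~\ref{thm:estimate} with $\omega_0=\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tori}]
Suppose $A<1/(n+1)$. We may choose $\Delta$ inside the open unit disk. Then $|z_1|<|z_0|$ on $T_\Delta$. The unitary transformation exchanging $z_0$ and $z_1$ is Hamiltonian, and it displaces $T_\Delta$.

Suppose $A\ge1/(n+1)$. By Proposition~\ref{prop:heavy}, the torus $T(A)$ is non-displaceable. A homogeneous quasimorphism is conjugation invariant, so every Hamiltonian image of $T(A)$ is heavy for $\zeta_A$. If such an image missed the Clifford torus, a function equal to $0$ on one torus and $1$ on the other would contradict~\eqref{eq:superheavy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qm}]
Put $\nu_A=-\zeta_A$. By Proposition~\ref{prop:zeta}, this is a Hofer-Lipschitz Calabi quasimorphism on $\tHam(\CP^n)$. The class $\Theta'=[\pt]^{-1}$ is integral, so \eqref{eq:integral} bounds the defect independently of $A$.

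For the trivial valuation on $\C$, the function $\zeta_{1,v}$ is, up to sign, the quasimorphism of Entov and Polterovich. They proved that it vanishes on $\pi_1\Ham(\CP^n)$~\cite{EP03}. Hence $I=0$ in Proposition~\ref{prop:zeta}(b), and every $\nu_A$ descends to $\Ham(\CP^n)$. The formula for $\nu_A(\phi_F)$ follows from Proposition~\ref{prop:heavy} and~\eqref{eq:superheavy}.

Given finitely many distinct areas, represent them by nested disks with disjoint boundaries. The corresponding tori are disjoint, so a normalized function can take arbitrary constant values on them. This proves linear independence.

Finally, choose a smooth family of nested disks $\Delta_r$, $r\in[0,1]$, with areas in $(\frac1{n+1},\frac1n)$, whose boundaries foliate an annulus. The tori $T_{\Delta_r}$ foliate a compact submanifold with boundary. So there is a smooth function $f$ on $\CP^n$ equal to $r$ on $T_{\Delta_r}$. Lemma~\ref{lm:flats} gives the flat.
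\end{proof}

\section{Monotone tori and the quadric}\label{sec:quadric}

\subsection{Valuations as flux}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The values of $\rho$ lie in a number field. One of them is not a unit, so there is a finite prime at which $\xi=v\circ\rho\in H^1(L;\R)$ is nonzero. Let $\kk$ be the completion at that prime.

Identify a Weinstein neighborhood of $L$ with a neighborhood of $L\times\{0\}$ in $L\times H^1(L;\R)$, and put $L_r=L\times\{r\xi\}$. Choose the sign of the identification so that moving from $L$ to $L_r$ adds $r\xi(\partial B)$ to the area of $B$.

Let $\psi_r$ be a smooth isotopy of $X$, starting at the identity, with $\psi_r(L)=L_r$. For small $r$, the form $\omega_0=(\psi_r)_*\omega$ is $C^0$-close to $\omega$. So it is a monotone model for $L_r$, and
\[
 \omega(B)-\omega_0(B)=r\,v\bigl(\rho(\partial B)\bigr).
\]
This is~\eqref{eq:flux} for the valuation $rv$. The diffeomorphism $\psi_r$ identifies $(X,\omega,L)$ with $(X,\omega_0,L_r)$. Hence $HF(L_r,\rho)\ne0$ by~\ref{L2}. By Theorem~\ref{thm:estimate}, the torus $L_r$ is heavy for $\zeta_{e,rv}$ whenever $\cL(e)\ne0$, and in particular for $e=1$.

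The tori $L_r$ are therefore non-displaceable, and they are pairwise disjoint. A linear function on $H^1(L;\R)$, rescaled and cut off, satisfies the hypothesis of Lemma~\ref{lm:flats}.
\end{proof}

\subsection{The quadric}

\begin{proof}[Proof of Corollary~\ref{cor:quadric}]
Kim~\cite{Kim23} proved that the monotone Gelfand--Zeitlin torus in $Q^n$ has potential
\[
 W=\frac1{x_n}+\frac{x_n}{x_{n-1}}+\dots+\frac{x_3}{x_2}+\frac{x_2}{x_1}+2x_2+x_1x_2.
\]
The derivative in $x_1$ vanishes at $x_1=1$. The remaining critical point equations then say that the $n$ numbers
\[
 \frac1{x_n},\quad\frac{x_n}{x_{n-1}},\quad\dots,\quad\frac{x_3}{x_2},\quad4x_2
\]
are equal. Their product is $4$. So there is a critical point with $x_n=4^{-1/n}$, which is not a unit, and Theorem~\ref{thm:general} applies.

The minimal Chern number of $Q^n$ is $n$. The algebra $QH_{2n}(Q^n;\kk)$ has basis $1,[\pt]q$, with $([\pt]q)^2=1$; see~\cite{Bea95}. Since $QH_0=q^{-1}QH_{2n}$, the idempotents
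\[
 e_\pm=\tfrac12(1\pm[\pt]q)
\]
are simple. Their sum is $1$, so one of them, say $e$, satisfies $\cL(e)\ne0$. Thus $\zeta_r=\zeta_{e,rv}$ is a homogeneous quasimorphism on $\tHam(Q^n)$ for which $L_r$ is heavy.

By Proposition~\ref{prop:zeta}(b), the differences $\zeta_r-\zeta_0$ descend to $\Ham(Q^n)$. The tori $L_r$ are disjoint, so \eqref{eq:superheavy} shows that these differences, for $0<r<\epsilon$, are linearly independent.
\end{proof}

\begin{rem}
For even $n>2$, the prime $2$ has an enumerative source. Put $q=1$, and let $h$ be the hyperplane class and $P$ the class of the real Lagrangian sphere. Then $P\star P=(-1)^{n/2}(h^{\star n}-4)$. Kosloff's two characters send $h$ to zero and $P\star P$ to twice the three-point disk count, which is $\pm2$~\cite{Kos26}. The other characters send $P$ to zero, and hence send $h$ to an $n$-th root of $4$. This root is the non-unit holonomy $1/x_n$ used above.
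\end{rem}

\begin{thebibliography}{99}

\bibitem{Alb05} P.~Albers, \emph{On the extrinsic topology of Lagrangian submanifolds}, Int. Math. Res. Not. (2005); erratum, ibid. (2010).

\bibitem{Aur07} D.~Auroux, \emph{Mirror symmetry and T-duality in the complement of an anticanonical divisor}, J. G\"okova Geom. Topol. \textbf{1} (2007).

\bibitem{Bea95} A.~Beauville, \emph{Quantum cohomology of complete intersections}, Mat. Fiz. Anal. Geom. \textbf{2} (1995).

\bibitem{BC07} P.~Biran and O.~Cornea, \emph{Quantum structures for Lagrangian submanifolds}, arXiv:0708.4221; and \emph{Rigidity and uniruling for Lagrangian submanifolds}, Geom. Topol. \textbf{13} (2009).

\bibitem{BC12} P.~Biran and O.~Cornea, \emph{Lagrangian topology and enumerative geometry}, Geom. Topol. \textbf{16} (2012).

\bibitem{CO06} C.-H.~Cho and Y.-G.~Oh, \emph{Floer cohomology and disc instantons of Lagrangian torus fibers in Fano toric manifolds}, Asian J. Math. \textbf{10} (2006).

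\bibitem{CGHMSS} D.~Cristofaro-Gardiner, V.~Humili\`ere, C.~Y.~Mak, S.~Seyfaddini, and I.~Smith, \emph{Quantitative Heegaard Floer cohomology and the Calabi invariant}, Forum Math. Pi \textbf{10} (2022).

\bibitem{EP03} M.~Entov and L.~Polterovich, \emph{Calabi quasimorphism and quantum homology}, Int. Math. Res. Not. (2003).

\bibitem{EP09} M.~Entov and L.~Polterovich, \emph{Rigid subsets of symplectic manifolds}, Compos. Math. \textbf{145} (2009).

\bibitem{EL15} J.~D.~Evans and Y.~Lekili, \emph{Floer cohomology of the Chiang Lagrangian}, Selecta Math. \textbf{21} (2015).

\bibitem{Far04} M.~Farber, \emph{Topology of closed one-forms}, Math. Surveys Monogr. \textbf{108}, Amer. Math. Soc., 2004.

\bibitem{Fuk10} K.~Fukaya, \emph{Cyclic symmetry and adic convergence in Lagrangian Floer theory}, Kyoto J. Math. \textbf{50} (2010).

\bibitem{FOOO12} K.~Fukaya, Y.-G.~Oh, H.~Ohta, and K.~Ono, \emph{Toric degeneration and nondisplaceable Lagrangian tori in $S^2\times S^2$}, Int. Math. Res. Not. (2012).

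\bibitem{FOOO13} K.~Fukaya, Y.-G.~Oh, H.~Ohta, and K.~Ono, \emph{Lagrangian Floer theory over integers: spherically positive symplectic manifolds}, Pure Appl. Math. Q. \textbf{9} (2013).

\bibitem{FOOO19} K.~Fukaya, Y.-G.~Oh, H.~Ohta, and K.~Ono, \emph{Spectral invariants with bulk, quasi-morphisms and Lagrangian Floer theory}, Mem. Amer. Math. Soc. \textbf{260} (2019).

\bibitem{Kaw22} Y.~Kawamoto, \emph{Homogeneous quasimorphisms, $C^0$-topology and Lagrangian intersection}, Comment. Math. Helv. \textbf{97} (2022).

\bibitem{KS24} Y.~Kawamoto and E.~Shelukhin, \emph{Spectral invariants over the integers}, Adv. Math. (2024).

\bibitem{Kim23} Y.~Kim, \emph{Disk potential functions for quadrics}, J. Fixed Point Theory Appl. \textbf{25} (2023).

\bibitem{Kos26} E.~Kosloff, \emph{Open WDVV equations for non-commutative families of bounding cochains}, arXiv preprint, October 2026.

\bibitem{MS12} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

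\bibitem{PT20} J.~Pascaleff and D.~Tonkonog, \emph{The wall-crossing formula and Lagrangian mutations}, Adv. Math. \textbf{361} (2020).

\bibitem{PS23} L.~Polterovich and E.~Shelukhin, \emph{Lagrangian configurations and Hamiltonian maps}, Compos. Math. \textbf{159} (2023).

\bibitem{TV18} D.~Tonkonog and R.~Vianna, \emph{Low-area Floer theory and non-displaceability}, J. Symplectic Geom. \textbf{16} (2018).

\bibitem{Ush10} M.~Usher, \emph{The sharp energy-capacity inequality}, Commun. Contemp. Math. \textbf{12} (2010).

\bibitem{UZ16} M.~Usher and J.~Zhang, \emph{Persistent homology and Floer--Novikov theory}, Geom. Topol. \textbf{20} (2016).

\bibitem{Zap15} F.~Zapolsky, \emph{The Lagrangian Floer-quantum-PSS package and canonical orientations in Floer theory}, arXiv:1505.02326.

\end{thebibliography}
\end{document}
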